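\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\y}{{\bf y}}
\newcommand{\g}{{\bf g}}
\newcommand{\II}{{\rm II}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Sh}{\mathcal{S}}

\title[The Lavrentiev Phenomenon for Hyperbolic Plates]{The Lavrentiev Phenomenon for the Bending of Hyperbolic Plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{BGM}, a finite element method for prestrained plates was used to compute the rippled shapes of negatively curved discs. As its thickness vanishes, such a plate minimizes the bending energy among $H^2$ isometric immersions, and the computations of \cite{GV,SV} suggest that nonsmooth immersions do better than all smooth ones. We prove that this is so. On the hyperbolic disc of large radius $R$, the minimal bending energy is comparable to the area, whereas every $C^2$ isometric immersion has energy at least $c\log R$ times the area. A local form of this estimate shows that the singularities of every minimizer have positive density, uniformly in $R$. We also establish the conjectured exponential growth of the maximal curvature of $C^2$ immersions. Finally, we deduce that minimizers of the stretching and bending energy lose regularity as the thickness tends to zero.
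\end{abstract}

\maketitle

\section{Introduction}

Thin sheets that grow more near their edge than at their center develop ripples. Leaves and petals are familiar examples, and the effect can be reproduced with hydrogel discs programmed to have constant negative curvature \cite{KVS}. Such sheets are modeled as prestrained plates: a target metric $\g$ is prescribed on the midplane, and the energy has a stretching part and a bending part \cite{ESK}. Bonito, Guignard, and Morvant \cite{BGM} discretize this energy, prove that the discrete minimizers converge, and simulate rippled discs. The limit of vanishing thickness was derived from three-dimensional elasticity in \cite{FJM,LP}, and its numerical approximation is analyzed in \cite{BGNY}.

We study the limit problem in the model case where $(B_R,\g)$ is a geodesic disc of radius $R$ in the hyperbolic plane $\mathbb H^2$. It reads
\begin{equation}\label{eq:problem}
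 \min_{\y\in\A}\W(\y),\qquad \W(\y):=\int_{B_R}|\II(\y)|^2\,dA,
\end{equation}
where $\II(\y)$ is the second fundamental form and
\[
 \A:=\{\y\in[H^2(B_R)]^3 \ |\ \nabla\y^T\nabla\y=\g\ \text{a.e.}\}.
\]
Although the whole of $\mathbb H^2$ has no smooth isometric immersion into $\mathbb R^3$ \cite{Hilbert}, the set $\A$ contains smooth maps for every $R$. The question is whether the energy selects them.

For the other signs of the curvature, smooth maps are enough. Flat $H^2$ isometric immersions of convex or sufficiently regular domains are strong limits of smooth ones \cite{Pakzad,Hornung}, and $H^2$ isometric immersions of smooth positively curved metrics are smooth \cite{HV}. For negative curvature, Gemmer and Venkataramani \cite{GV} constructed piecewise smooth immersions with a \emph{branch point}, where more than two asymptotic curves cross. They found numerically that these have less energy than their smooth counterparts; see also \cite{GSSV}. Shearman and Venkataramani \cite{SV} developed a theory of such surfaces. From computations and scaling arguments, they conjectured that the optimal maximal curvature grows like $e^{cR}$ for $C^2$ immersions and like $e^{c\sqrt R}$ for branched ones. They proposed the resulting Lavrentiev phenomenon, that is, a gap between the smooth and the nonsmooth infimum, as the reason why hyperbolic sheets carry distributed defects.

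It is known that $C^2$ isometric immersions need not be dense among $H^2$ ones when the curvature is negative; see \cite{SV} and the recent work of Derfner, Kupferman, and Maor \cite{DKM}. Non-density does not imply a gap between the infima, however. That requires a lower bound on the energy of \emph{all} smooth immersions which exceeds the energy of some nonsmooth one. To our knowledge, no such bound has been available.

\subsection{Contributions}
Our main result is Theorem~\ref{thm:main}. First, it establishes the Lavrentiev phenomenon for \eqref{eq:problem}, with an unbounded ratio. For large $R$,
\[
 \min_{\A}\W\le 26\,|B_R|,\qquad\text{whereas}\qquad \inf_{\A\cap C^2}\W\ge c\,|B_R|\log R .
\]
Second, it describes the true minimizers, with no assumption on their structure. All of $B_R$, except for a fraction $C/\log\ell$ of its area, lies within distance $\ell$ of a point near which the minimizer is not $C^2$. The constant $C$ does not depend on $R$, and these defects cannot be removed by approximation. Third, the maximal curvature of a $C^2$ immersion is at least $ce^{R/3}$, which proves the part of the conjecture of \cite{SV} that concerns $C^2$ immersions.

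The lower bound is the heart of the paper. Most of the area of $B_R$ is near the rim, so large curvature deep inside the disc may cost very little. We show instead that smoothness has a price at the rim itself. In a $C^2$ immersion, two families of asymptotic curves can merge only through a \emph{hairpin}, a curve that rises from some depth $t$ to the rim and then returns to that depth. A hairpin costs energy $ce^t$ near its tip. Each range of depths $[d,7d]$ with $\sqrt R\le d\lesssim R$ needs hairpins whose total cost is comparable to $|B_R|$, and there are about $\log R$ disjoint ranges.

For the upper bound we need a competitor. We build it with the insertion of sectors introduced in \cite{GV,GSSV,SV}, placing the branch points so that the curvature stays bounded. In particular, the rate $e^{c\sqrt R}$ is an overestimate.

We do not know whether $\log R$ is the true order of the ratio, and we do not prove that the defects of minimizers are branch points. Our constants are not optimized, so the results do not locate the radius at which the gap opens.

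\subsection{Outline}
Section~\ref{sec:model} describes the model and recalls two classical theorems. In Section~\ref{sec:curves} we study the asymptotic curves of a $C^2$ immersion near the rim. The main theorem and the lower bound are in Section~\ref{sec:gap}, and the competitor is constructed in Section~\ref{sec:competitor}. Section~\ref{sec:thickness} returns to plates of positive thickness.

\subsection{Notation}
Unless stated otherwise, lengths, areas, gradients of scalar functions, and norms of tensors refer to the hyperbolic metric. We write $(r,\psi)$ for geodesic polar coordinates about the center $o$ of the open disc $B_R$, and $B_\ell(x)$ for the open disc of radius $\ell$ about $x$. The symbol $|\cdot|$ also denotes the area of a region and the Lebesgue measure of a subset of $\mathbb R$. For $R\ge1$, $|B_R|$ is comparable to $e^R$. The letters $c,C$ stand for positive absolute constants, and $p\lesssim q$ means $p\le Cq$.

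\section{The Bending Model for Hyperbolic Plates}\label{sec:model}

\subsection{Problem Setting and Preliminaries}
We identify $B_R$ with a Euclidean disc through the coordinates ${\bf x}=2\sinh(r/2)(\cos\psi,\sin\psi)$. In these coordinates $\g$ is smooth and $\det\g=1$, so that $dA=d{\bf x}$. For $\y\in\A$ with unit normal $\boldsymbol\nu$, the Gauss formula and the Gauss equation hold almost everywhere:
\begin{equation}\label{eq:gauss}
 \partial_{ij}\y=\Gamma_{ij}^k\partial_k\y+\II_{ij}\boldsymbol\nu,\qquad \det(\g^{-1}\II)=-1 .
\end{equation}
By the first relation, $\W(\y)$ is the squared $L^2$ norm of the covariant Hessian of $\y$. Hence $\W$ is strongly continuous and weakly lower semicontinuous in $H^2$, and the direct method gives a minimizer of \eqref{eq:problem}. By the second relation,
\begin{equation}\label{eq:trivial}
 \W(\y)\ge 2|B_R|\qquad\forall\,\y\in\A .
\end{equation}

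In the absence of creases, the energy of \cite{BGM} for thickness $\theta$ and Lam\'e coefficients $\mu>0$, $\lambda\ge0$ is $E=E^S+\theta^2E^B$, where
\begin{align*}
 E^S(\y)&:=\frac18\int_{B_R}\big(2\mu|{\bf M}|^2+\lambda\,{\rm tr}({\bf M})^2\big),\\
 E^B(\y)&:=\frac1{24}\sum_{m=1}^3\int_{B_R}\Big(2\mu|{\bf N}_m|^2+\frac{2\mu\lambda}{2\mu+\lambda}{\rm tr}({\bf N}_m)^2\Big).
\end{align*}
Here ${\bf M}:=\g^{-1/2}(\nabla\y^T\nabla\y-\g)\g^{-1/2}$, ${\bf N}_m:=\g^{-1/2}D^2y_m\g^{-1/2}$, and the matrix norms are Euclidean. Inserting \eqref{eq:gauss} gives
\begin{equation}\label{eq:EB}
 E^B=\kappa\W+\text{const}\quad\text{on }\A,\qquad \kappa:=\frac{\mu(\mu+\lambda)}{6(2\mu+\lambda)} .
\end{equation}
Thus $E^B$ and $\W$ have the same minimizers in $\A$.

We call $\y\in\A$ \emph{smoothable} on an open set $U\subset B_R$ if, for every open $U'\Subset U$, it is a strong $H^2(U')$ limit of $C^2$ isometric immersions of $U'$. This holds in particular if $\y$ is $C^2$ on $U$. The regular set at scale $\ell$ is the relatively closed set
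\[
 \Reg_\ell(\y):=\{x\in B_R\ |\ \y\text{ is smoothable on }B_\ell(x)\cap B_R\}.
\]

\subsection{Asymptotic Coordinates and Reconstruction}
We use the following two results. For the first, see also \cite{DS} and \cite[Section 3.1]{SV}.

\begin{thm}[Hartman--Wintner \cite{HW}]\label{thm:HW}
Let $\y$ be a $C^2$ immersion with Gaussian curvature $-1$. Near each point there are $C^1$ coordinates $(u,v)$ in which $\y_u$ and $\y_v$ are unit asymptotic vectors, and the mixed derivative $\y_{uv}=\y_{vu}$ exists and is continuous.
\end{thm}

\begin{thm}[Mardare \cite{Mardare}]\label{thm:Mardare}
On a connected and simply connected open subset of $\mathbb R^2$, let a metric of class $W^{1,\infty}_{\rm loc}$ and a symmetric tensor of class $L^\infty_{\rm loc}$ satisfy the Gauss and Codazzi equations in the sense of distributions. Then they are the fundamental forms of a $W^{2,\infty}_{\rm loc}$ immersion into $\mathbb R^3$.
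\end{thm}

Let $\y$ be a $C^2$ isometric immersion of a simply connected domain $Q\subset\mathbb H^2$. We can choose continuous unit asymptotic fields $X,Y$ on $Q$ so that the oriented angle $\varphi$ from $X$ to $Y$ lies in $(0,\pi)$. By Theorem~\ref{thm:HW}, the dual coframe is $(du,dv)$ for two $C^1$ functions $u,v$ on $Q$. The flows of $X$ and $Y$ are translations in these local coordinates, so they are unique and depend continuously on the initial point. Differentiating $|\y_u|^2=|\y_v|^2=1$ shows that $\y_{uv}$ is normal to the surface. Therefore
\begin{equation}\label{eq:parallel}
 Y\text{ is parallel along the integral curves of }X .
\end{equation}
The principal curvatures have moduli $\tan(\varphi/2)$ and $\cot(\varphi/2)$. With $w:=1/\sin\varphi$, we have
\begin{equation}\label{eq:w}
 |\nabla v|=w,\qquad w\,dA=du\,dv,\qquad |\II|^2=4w^2-2\ge 2w^2 .
\end{equation}

\section{Asymptotic Curves near the Rim}\label{sec:curves}

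We use the \emph{depth} $\delta:=R-r$ and the rescaled angle $z:=e^R\psi$ as coordinates. For $r\ge1$,
\begin{equation}\label{eq:coords}
 2e^{\delta}\le|\nabla z|\le3e^{\delta},\qquad dA=|\nabla z|^{-1}d\delta\,dz .
\end{equation}
For $10\le L\le R-4$, a \emph{box of depth $L$} in $B_R$ is a set
\[
 Q=\{0<\delta<L,\ z\in I\},\qquad 100e^L\le|I|\le200e^L,
\]
where $I$ is an open interval. Since $|I|<2\pi e^R$, a box is simply connected. We denote by $I'$ the middle third of $I$.

Throughout this section, $\y$ is a $C^2$ isometric immersion of a box $Q$. A \emph{leaf} is a maximal integral curve of $X$ in $Q$, parametrized by arclength $s$. The depth of a leaf, or of an arc of a leaf, is the supremum of $\delta$ on it.

\subsection{Leaves and Arches}
The first lemma plays the role that the Hazzidakis formula has in the classical proof of Hilbert's theorem. It involves only one leaf.

\begin{lemma}[Transport along a leaf]\label{lem:transport}
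Leaves are injective curves. Let $\gamma$ be a compact arc of a leaf and let $0\le t\le L$. If $\delta\ge t$ at both endpoints of $\gamma$, then
\begin{equation}\label{eq:budget}
 \int_\gamma e^{-\delta}\sin\varphi\,ds\le 2e^{-t}.
\end{equation}
If $\delta\le t$ on all of $\gamma$, then
\begin{equation}\label{eq:width}
 \max_\gamma z-\min_\gamma z\le4\pi e^{t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be a continuous determination along the leaf of the angle from $\partial_r$ to $Y$. The angle from $\partial_r$ to $X$ is $\alpha-\varphi$. Together with \eqref{eq:parallel}, this gives
\[
 r'=\cos(\alpha-\varphi),\qquad \psi'\sinh r=\sin(\alpha-\varphi),\qquad \alpha'=-\psi'\cosh r,
\]
and hence
\begin{equation}\label{eq:monotone}
 (\sinh r\sin\alpha)'=\cosh r\sin\varphi>0 .
\end{equation}
Since $\sinh r\sin\alpha$ is a function on $Q$, leaves are injective. If $\delta\ge t$ at the endpoints, integration yields $\int_\gamma\cosh r\sin\varphi\,ds\le2\sinh(R-t)$, which implies \eqref{eq:budget}.

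By \eqref{eq:monotone}, $\sin\alpha$ vanishes at most once on a leaf. Thus $\alpha$ stays in an interval of length $2\pi$, and $|\int\cosh r\,d\psi|\le2\pi$ on every arc. Assume that $\delta\le t$ on $\gamma$, and that the extreme values $\psi_-\le\psi_+$ of $\psi$ on $\gamma$ are distinct. Choose a subarc $\gamma'$, oriented from $\{\psi=\psi_-\}$ to $\{\psi=\psi_+\}$, which meets these two rays only at its endpoints. For $0<\rho<R-t$, the arc $\gamma'$, two radial segments, and an arc of $\{r=\rho\}$ bound a Jordan domain. By Green's formula its area is
\[
 \int_{\gamma'}\cosh r\,d\psi-(\psi_+-\psi_-)\cosh\rho .
\]
The area is positive, so $(\psi_+-\psi_-)\cosh\rho\le2\pi$. Letting $\rho\to R-t$ gives \eqref{eq:width}.
\end{proof}

By \eqref{eq:budget} with $t=0$, a leaf has finite length inside any compact subset of $Q$. Consequently it eventually leaves every compact subset, in both directions.

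A leaf is \emph{central} if it meets $\{z\in I'\}$. By \eqref{eq:width}, the values of $z$ on a central leaf stay at least $20e^L$ away from the endpoints of $I$. A central leaf $\gamma$ of depth less than $L$ is called an \emph{arch}. Both of its ends tend to $\partial B_R$. It therefore attains its depth and divides $B_R$ into two components, and we write $V(\gamma)$ for the one that does not contain $o$. We record three elementary properties.
\begin{enumerate}
\item[(A1)] The radial segment from $o$ to any point of $V(\gamma)$ meets $\gamma$. Hence, on $V(\gamma)$, the function $\delta$ is less than the depth of $\gamma$, and $z$ takes only values that it takes on $\gamma$.
\item[(A2)] The set $V(\gamma)$ is contained in $Q$ and is a union of leaves.
\item[(A3)] If $\gamma\ne\gamma'$ are arches with $\gamma\not\subset V(\gamma')$ and $\gamma'\not\subset V(\gamma)$, then $V(\gamma)\cap V(\gamma')=\emptyset$. Indeed, the connected set $\gamma\cup V(\gamma)$ then misses $\gamma'$ and is not contained in $V(\gamma')$.
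\end{enumerate}

Let $x$ lie on a central leaf, with $3\le\delta(x)\le L-3$. By \eqref{eq:coords}, $B_2(x)\Subset Q$. Starting from $x$, follow $\pm Y$ for a time $\tau\in(0,1)$, and then follow $X$ for a time $s\in(0,1)$. At the resulting point, $(u,v)=(u(x)+s,v(x)\pm\tau)$. So for each sign we obtain an injectively parametrized subset of $B_2(x)$, on which $w\,dA=ds\,d\tau$. We call it a \emph{unit square at $x$}.

The next lemma controls the deep leaves in terms of
\[
 F(t):=\int_{Q\cap\{\delta>t\}}w\,dA .
\]

\begin{lemma}[Deep leaves]\label{lem:deep}
\ 
\begin{enumerate}
\item[(i)] For $3\le t\le L-3$, the number of arches of depth exactly $t$ is at most $F(t-2)$.
\item[(ii)] Let $t_1\ge0$ and $t_1+2\le t_2<L$. The points of $\Lambda:=Q\cap\{t_1<\delta<t_1+1\}$ whose leaf has depth greater than $t_2$ form a set of area at most $2eF(t_2-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
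Let $x$ be a deepest point of an arch $\gamma$ of depth $t$. One of the fields $\pm Y$ points into $V(\gamma)$ at $x$. Its integral curve cannot return to $\gamma$, because $v$ is strictly monotone along it and constant on $\gamma$. By (A2), the corresponding unit square lies in $V(\gamma)$, and it contributes $1$ to $F(t-2)$. By (A1) and (A3), distinct arches of equal depth have disjoint sets $V(\gamma)$. This proves (i).

A leaf $\gamma$ of depth greater than $t_2$ that meets $\Lambda$ has length at least $1$ in $\{\delta>t_2-1\}$. On the other hand, \eqref{eq:budget} with $t=t_1$ gives $\int_{\gamma\cap\Lambda}\sin\varphi\,ds\le2e$. The components of the level sets of $v$ are the leaves, and $|\nabla v|=1/\sin\varphi$. By the coarea formula, the area in (ii) is at most
\[
 2e\int_{\mathbb R}{\rm length}\big(\{v=\xi\}\cap\{\delta>t_2-1\}\big)\,d\xi=2eF(t_2-1).\qedhere
\]
\end{proof}

\subsection{Hairpins}
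Let $6\le t<L$. A point $P$ of a central leaf is a \emph{tip of order $t$} if $\delta(P)=3$ and the leaf reaches $\{\delta=t\}$ on both sides of $P$. It is then also a tip of every order in $[6,t]$.

\begin{lemma}[Cost of a hairpin]\label{lem:hairpin}
If $P$ is a tip of order $t$, then
\[
 \int_{B_2(P)}w^2\,dA\ge\tfrac12e^{t-5}\qquad\text{and}\qquad \sup_{B_2(P)}w\ge\tfrac12e^{t-5}.
\]
\end{lemma}

\begin{proof}
Follow the leaf from $P$ in both directions until it first reaches $\{\delta=t\}$, and call the resulting arc $\beta$. Together with the segment of $Q\cap\{\delta=t\}$ between its endpoints, $\beta$ bounds a Jordan domain $U\Subset Q$. One of the fields $\pm Y$ points into $U$ at $P$. Let $P_\tau$, $0<\tau<1$, be its integral curve. Since $v(P_\tau)\ne v(P)$ and $\delta(P_\tau)<4$, this curve stays in $U$.

The leaf through $P_\tau$ leaves $\overline U$ in both directions and does not meet $\beta$. Hence it also reaches $\{\delta=t\}$ in both directions. Its arc $\gamma_\tau$ of length $1$ starting at $P_\tau$ lies in $\{\delta<5\}$, so it is part of an arc with both endpoints on $\{\delta=t\}$. Estimate \eqref{eq:budget} and the Cauchy--Schwarz inequality give
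\[
 \int_{\gamma_\tau}\sin\varphi\,ds\le2e^{5-t},\qquad \int_{\gamma_\tau}w\,ds\ge\tfrac12e^{t-5}.
\]
The arcs $\gamma_\tau$ fill a unit square at $P$, on which $w^2dA=w\,ds\,d\tau$. Both claims follow.
\end{proof}

For an integer $k$ with $6\le k<L$, we define the \emph{shadow} of the tips of order $k$ by
\[
 \Sh_k:=\{\zeta\in I'\ |\ |\zeta-z(P)|<40e^k\text{ for some tip }P\text{ of order }k\}.
\]
It is essential that the energy controls the sum of the measures of all the shadows.

\begin{lemma}[Total size of the shadows]\label{lem:shadows}
There holds
\[
 \sum_{6\le k<L}|\Sh_k|\lesssim\int_Qw^2\,dA .
\]
\end{lemma}

\begin{proof}
For each integer $j$ such that $\{j\le z<j+1\}$ contains a tip, choose there a tip $P_j$ of largest integer order $k_j$. Then
\[
 \sum_k|\Sh_k|\le\sum_j\sum_{k=6}^{k_j}(80e^k+1)\lesssim\sum_je^{k_j}\lesssim\sum_j\int_{B_2(P_j)}w^2\,dA
\]
by Lemma~\ref{lem:hairpin}. Since $|\nabla z|\le3e^5$ on the discs $B_2(P_j)$, their overlap is bounded by an absolute constant.
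\end{proof}

\section{The Lavrentiev Gap}\label{sec:gap}

We first state the main theorem. It combines a lower bound on boxes, proved in this section, with the competitor of Section~\ref{sec:competitor}.

\begin{thm}[Lavrentiev gap and density of defects]\label{thm:main}
There are absolute constants $c,C,R_0>0$ such that the following holds for $R\ge R_0$.
\begin{enumerate}
\item[(i)] The minimal energy satisfies $2|B_R|\le\min_{\A}\W\le26|B_R|$, whereas every $C^2$ isometric immersion $\y$ of $B_R$ satisfies
\begin{equation}\label{eq:smooth}
 \W(\y)\ge c\,|B_R|\log R,\qquad \sup_{B_R}|\II(\y)|\ge c\,e^{R/3}.
\end{equation}
\item[(ii)] For every $\y\in\A$ and $2\le\ell\le2R$,
\begin{equation}\label{eq:density}
 |\Reg_\ell(\y)|\le C\,\frac{\W(\y)}{\log\ell}.
\end{equation}
\item[(iii)] Let $\y$ be a minimizer of \eqref{eq:problem}. Then $\y$ is not smoothable on $B_R$, and $|\Reg_\ell(\y)|\le C|B_R|/\log\ell$ for all $\ell\ge2$. Moreover, there are at least $c|B_R|$ points, at mutual distances at least $1$, none of which has a neighborhood where $\y$ is $C^2$.
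\end{enumerate}
\end{thm}

Discs cut from the universal cover of the pseudosphere are smooth and satisfy $\sup|\II|\lesssim e^{2R}$; see \cite[Section 4]{GV}. By \eqref{eq:smooth}, the logarithm of the optimal maximal curvature of $C^2$ immersions is therefore comparable to $R$.

The key step shows that a box contains either many hairpins or many deep leaves. It is here that the continuous dependence of a leaf on its initial point, which fails at a branch point, is decisive.

\begin{prop}[Three depths inequality]\label{prop:three}
Let $\y$ be a $C^2$ isometric immersion of a box of depth $L$. If the integers $t_1,t_2,t_3$ satisfy $t_1\ge6$ and $t_1+2\le t_2<t_3\le L-3$, then
\begin{equation}\label{eq:three}
 e^L\lesssim\sum_{k=t_1}^{t_3}|\Sh_k|+e^{t_1}F(t_2-1)+e^{t_2}F(t_3-2).
\end{equation}
\end{prop}

\begin{proof}
We may assume that the right-hand side is finite. Call an arch \emph{shallow} if its depth is at most $t_2$, and set $\Sh:=\bigcup_{k=t_1}^{t_3}\Sh_k$. Let $G$ be the set of $\zeta\in I'\setminus\Sh$ for which there are a shallow arch $\beta$ and a point $x\in V(\beta)$ with $z(x)=\zeta$ and $\delta(x)>t_1$. We proceed in four steps.

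\smallskip\noindent
{\em Step 1: The complement of $G\cup\Sh$.}
Let $t_1<\delta(x)<t_1+1$ and $z(x)\in I'\setminus(G\cup\Sh)$. Either the leaf through $x$ has depth greater than $t_2$, or it is a shallow arch that is not contained in $V(\beta)$ for any shallow arch $\beta$. By (A3), the arches $\gamma$ of the second kind have pairwise disjoint open sets $V(\gamma)$. There are thus only countably many of them, and they cover a null set. Lemma~\ref{lem:deep}(ii) and \eqref{eq:coords} give
\[
 |I'\setminus(G\cup\Sh)|\lesssim e^{t_1}F(t_2-1).
\]

It remains to show that $|G|\le26e^{t_2}F(t_3-2)$. Let $\zeta_1,\dots,\zeta_n\in G$ have mutual distances greater than $13e^{t_2}$. We shall find $n$ distinct arches of depth $t_3$. Lemma~\ref{lem:deep}(i) then gives $n\le F(t_3-2)$, and the bound on $|G|$ follows by taking a maximal such family.

Let $\beta_i$ and $x_i\in V(\beta_i)$ be associated with $\zeta_i$, and let $\sigma_i$ be the closed radial segment from $o$ to $x_i$. For $p\in\sigma_i\cap Q$, denote by $\gamma_p$ the leaf with $\gamma_p(0)=p$, and by $m(p)$ its depth. The function $m$ is lower semicontinuous, and $m(p)\ge\delta(p)>t_1$.

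\smallskip\noindent
{\em Step 2: No return from the rim.}
We claim the following.
\begin{enumerate}
\item[($*$)] Let $p\in\sigma_i\cap Q$, and let $P\in\gamma_p$ satisfy $\delta(P)=3$. If the arc from $p$ to $P$ has depth $t<t_3+1$, then $\delta<t$ on the part of $\gamma_p$ beyond $P$.
\end{enumerate}
Otherwise $P$ is a tip of order $t$, hence of order $k:=\lfloor t\rfloor\in[t_1,t_3]$. By \eqref{eq:width}, $|\zeta_i-z(P)|\le4\pi e^t<40e^k$. This means that $\zeta_i\in\Sh_k$, a contradiction.

\smallskip\noindent
{\em Step 3: Descent to depth $t_3$.}
Let $p\in\sigma_i\cap Q$ satisfy $m(p)\le t_3$. Then $\gamma_p$ is an arch, and we can choose $s_-<0<s_+$ with $\delta(\gamma_p(s_\pm))<3$. For $q\in\sigma_i$ near $p$, the arc $\gamma_q|_{[s_-,s_+]}$ is defined and depends continuously on $q$. Its depth is less than $t_3+1$, and $\delta<3$ at its endpoints. Applying ($*$) on each side of $q$, we obtain
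\[
 m(q)=\max_{[s_-,s_+]}\delta\circ\gamma_q .
\]
Thus the restriction of $m$ to $\sigma_i\cap Q$ is continuous at every point where $m\le t_3$.

By (A1), $\sigma_i$ meets $\beta_i$. Let $p_i$ be the intersection point closest to $o$, so that $m(p_i)\le t_2<t_3$. Move from $p_i$ towards $o$ for as long as $m<t_3$, and let $p_i^*$ be the endpoint of this segment. It lies in $Q$ because $m\ge\delta$. Lower semicontinuity gives $m(p_i^*)\le t_3$, and continuity then gives $m(p_i^*)=t_3$. All the leaves through $[p_i,p_i^*]$ are therefore arches of depth at most $t_3$, and the last one, $\gamma_i^*:=\gamma_{p_i^*}$, has depth exactly $t_3$.

\smallskip\noindent
{\em Step 4: The arches $\gamma_i^*$ are distinct.}
We prove that
\begin{equation}\label{eq:separate}
 x_j\in V(\gamma_q)\iff j=i,\qquad\text{for all }q\in[p_i,p_i^*].
\end{equation}
By (A1) and \eqref{eq:width}, $V(\beta_j)$ lies in $\{|z-\zeta_j|\le13e^{t_2}\}$ for every $j$. This gives \eqref{eq:separate} for $q=p_i$. It also shows that $[p_i,p_i^*]$ misses $V(\beta_j)$ for $j\ne i$, and the same is true for $j=i$ by the choice of $p_i$. The leaf through $x_j$ lies in $V(\beta_j)$ by (A2). Hence no $\gamma_q$ with $q\in[p_i,p_i^*]$ passes through any $x_j$.

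Next, when followed from $q$ in either direction, $\gamma_q$ cannot meet any $\sigma_j$ after passing through a point $P$ with $\delta(P)=3$. Suppose that it did, at a point $q'$. Let $t,t'\le t_3$ be the depths of the arcs from $q$ to $P$ and from $q'$ to $P$. Then ($*$) applied at $q$ gives $t'<t$, while ($*$) applied at $q'$ gives $t<t'$.

Now fix $j$, and let $\widehat B$ be the sphere obtained by adding a point $\infty$ to $B_R$. We have $x_j\in V(\gamma_q)$ if and only if the Jordan curve $\gamma_q\cup\{\infty\}$ has nonzero homology class in $\widehat B\setminus\{o,x_j\}$. Fix $p\in[p_i,p_i^*]$, take $s_\pm$ as in Step 3, and let $q\in[p_i,p_i^*]$ be near $p$. By the previous paragraph, the part of the Jordan curve outside $\gamma_q((s_-,s_+))$ is a path in the simply connected set $\widehat B\setminus\sigma_j$. It can be replaced by any other path in this set with the same endpoints without changing the class. The remaining part depends continuously on $q$ and avoids $o$ and $x_j$. So the class is locally constant in $q$, which proves \eqref{eq:separate}.

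Taking $q=p_i^*$ in \eqref{eq:separate} shows that $\gamma_1^*,\dots,\gamma_n^*$ are distinct, and the proof is complete.
\end{proof}

\begin{thm}[Lower bound on a box]\label{thm:box}
There is an absolute constant $L_0$ such that every $C^2$ isometric immersion of a box $Q$ of depth $L\ge L_0$ satisfies
\[
 \int_Q|\II|^2\,dA\gtrsim e^L\log L\qquad\text{and}\qquad\sup_Q|\II|\gtrsim e^{L/3}.
\]
\end{thm}

\begin{proof}
By \eqref{eq:w}, it is enough to prove both bounds for $w$. For the first, we may assume that $\int_Qw^2dA\le Le^L$. Since $|Q\cap\{\delta>t\}|\lesssim e^{L-t}$, the Cauchy--Schwarz inequality gives $F(t)\lesssim\sqrt L\,e^{L-t/2}$. Let $d$ be an integer with $\sqrt L\le d\le(L-3)/7$, and apply \eqref{eq:three} with $(t_1,t_2,t_3)=(d,3d,7d)$:
\[
 e^L\lesssim\sum_{k=d}^{7d}|\Sh_k|+\sqrt L\,e^{L-d/2}.
\]
For $L_0$ large, the last term is absorbed by the left-hand side. The admissible values of the form $d=8^j\lceil\sqrt L\rceil$, $j=0,1,\dots$, give at least $c\log L$ disjoint ranges $[d,7d]$. Summing over them and using Lemma~\ref{lem:shadows}, we obtain
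\[
 e^L\log L\lesssim\sum_k|\Sh_k|\lesssim\int_Qw^2\,dA .
\]

For the second bound, assume that $w_\infty:=\sup_Qw$ is finite, and let $d:=\lceil\log w_\infty\rceil+d_0$ with an integer $d_0\ge6$. By Lemma~\ref{lem:hairpin}, there are no tips of order $d$ or more. Moreover, $F(t)\lesssim w_\infty e^{L-t}$. If $3d\le L-3$, then \eqref{eq:three} with $(t_1,t_2,t_3)=(d,2d,3d)$ gives
\[
 e^L\lesssim w_\infty e^{L-d}\le e^{L-d_0},
\]
which is false when $d_0$ is a large absolute constant. Hence $3d>L-3$, that is, $w_\infty\gtrsim e^{L/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on the minimum are \eqref{eq:trivial} and Proposition~\ref{prop:competitor} below. Theorem~\ref{thm:box} with $L=R-4$ gives \eqref{eq:smooth}. This proves (i).

For $\ell$ below any fixed absolute constant, \eqref{eq:density} follows from \eqref{eq:trivial}. We may therefore assume that $L:=\ell/3$ exceeds both $L_0$ and $102$, and then $L\le R-5$. Divide the annulus $\{R-1-L<r<R\}$ into congruent sectors $Q_j^+$ such that the interiors $Q_j$ of the sets $Q_j^+\cap B_{R-1}$ are boxes of depth $L$ in $B_{R-1}$. Each $Q_j^+$ has area at most $Ce^L$ and diameter at most $2(L+1)+100<\ell$. If $Q_j^+$ contains a point $x\in\Reg_\ell(\y)$, then $Q_j\Subset B_\ell(x)\cap B_R$. In that case $\y$ is a strong $H^2(Q_j)$ limit of $C^2$ isometric immersions, and Theorem~\ref{thm:box} gives
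\[
 |Q_j^+|\log L\lesssim\int_{Q_j}|\II(\y)|^2\,dA .
\]
We sum over these $j$. The remaining disc $B_{R-1-L}$ has area at most $Ce^{-L}|B_R|\lesssim\W(\y)/\log\ell$. This proves (ii).

Let $\y$ be a minimizer. For $\ell\ge2R$, the set $\Reg_\ell(\y)$ is $B_R$ if $\y$ is smoothable on $B_R$, and is empty otherwise. By (i) and (ii), the first case is impossible for $R_0$ large, and $|\Reg_\ell(\y)|\lesssim|B_R|/\log\ell$ for all $\ell\ge2$. Fix an absolute constant $\ell$ with $|\Reg_\ell(\y)|\le|B_R|/2$. Among the points with no neighborhood where $\y$ is $C^2$, choose a maximal family with mutual distances at least $1$. The discs of radius $\ell+1$ about these points cover $B_R\setminus\Reg_\ell(\y)$, so there are at least $|B_R|/(2|B_{\ell+1}|)$ of them.
\end{proof}

\section{Construction of a Competitor}\label{sec:competitor}

It remains to prove the upper bound. As in \cite{GV,SV}, we glue together smooth pieces bounded by asymptotic curves, and we insert new sectors before the asymptotic angle gets too large. Throughout this section, $a:=\pi/8$.

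\subsection{Cells and Blocks}
A \emph{cell} is a closed rectangle in the $(u,v)$ plane together with a smooth solution $\varphi\in[a,7a]$ of $\varphi_{uv}=\sin\varphi$. We recall some classical facts. The metric $du^2+2\cos\varphi\,du\,dv+dv^2$ has curvature $-1$. Let $J$ be the rotation by $\pi/2$ for either orientation, and let $\epsilon=\pm1$. The shape operator
\begin{equation}\label{eq:shape}
 {\bf S}\partial_u=\epsilon J\partial_u,\qquad{\bf S}\partial_v=-\epsilon J\partial_v
\end{equation}
corresponds to $\II=\pm2\sin\varphi\,du\,dv$ and satisfies the Gauss and Codazzi equations. Its norm obeys
\begin{equation}\label{eq:26}
 |{\bf S}|^2\le\frac4{\sin^2a}-2=14+8\sqrt2<26 .
\end{equation}
The angles of a cell are $\varphi$ at the lower left and upper right corners, and $\pi-\varphi$ at the other two. The geodesic curvature with respect to the inner normal is $-\varphi'$ on the bottom and left sides and $\varphi'$ on the top and right sides, where $\varphi'$ is the derivative along the side.

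This leads to a \emph{matching rule}. Glue a segment made of top or right sides of cells to a segment made of bottom or left sides, by a translation of the parameter, and suppose that the two traces of $\varphi$ differ by a constant. Then the geodesic curvatures cancel. At an interior point of the segment where the traces jump by $j$, the total angles on the two sides are $\pi-j$ and $\pi+j$, so they add up to $2\pi$. Both conclusions also hold for any two segments with constant traces.

A \emph{profile} is a right-continuous function $f:[0,b]\to\mathbb R$ with finitely many jumps, all interior and downward, which is smooth up to the endpoints of each interval between the jumps and satisfies
\begin{equation}\label{eq:profile}
 f(0)=a,\qquad f\ge a,\qquad f(s)\le f(s')+2a\quad\text{for }s\le s'.
\end{equation}
Given a profile, Picard iteration provides a unique locally bounded solution of
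\begin{equation}\label{eq:goursat}
 \varphi(u,v)=f(u)+\int_0^u\!\!\int_0^v\sin\varphi,\qquad 0\le u\le b,\quad v\ge0 .
\end{equation}
On each vertical strip between the jumps of $f$, this is a Goursat problem with smooth data, so $\varphi$ is smooth up to the boundary of the strip. The jump of $\varphi$ across each separating line is constant, and $\varphi=a$ on $\{u=0\}$.

\begin{lemma}[Splitting of a block]\label{lem:block}
Let $f$ be a profile on $[0,b]$ with $f(b)\le3a$. There is $h\ge2a/b$ such that $\varphi(b,\cdot)$ increases on $[0,h]$ to the value $5a$, and $a\le\varphi\le7a$ on $[0,b]\times[0,h]$. Moreover, $\tilde f:=\varphi(\cdot,h)$ has a continuity point $b'\in(0,b)$ with $\tilde f(b')=3a$ such that
\[
 \tilde f|_{[0,b']}\qquad\text{and}\qquad\tilde f(b'+\cdot)-2a\ \text{ on }[0,b-b']
\]
are profiles with final value $3a$.
\end{lemma}

\begin{proof}
As long as $0<\varphi<\pi$, the integral in \eqref{eq:goursat} is nondecreasing in $u$, so $\varphi(\cdot,v)$ satisfies \eqref{eq:profile}. If in addition $\varphi(b,v)\le5a$, this gives $a\le\varphi(\cdot,v)\le7a$. Since $|\varphi_v|\le b$, these bounds persist by continuity until $\varphi(b,v)$ reaches $5a$. Up to that time, $b\sin a\le\varphi_v(b,v)\le b$. This proves the first assertion.

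Let $b':=\inf\{s\ |\ \tilde f\ge3a\text{ on }[s,b]\}$. Since $\tilde f(0)=a$ and $\tilde f(b)=5a$, we have $0<b'<b$. At $b'$, the left limit of $\tilde f$ is at most $3a$ and the right limit is at least $3a$. All jumps are downward, so both limits equal $3a$. The two functions in the statement then inherit \eqref{eq:profile} from $\tilde f$ and the choice of $b'$.
\end{proof}

We call $[0,b]\times[0,h]$ the \emph{block} of $f$, and $(b',h)$ its \emph{split point}. A block is a finite union of cells.

\subsection{Assembly}

\begin{prop}[Competitor]\label{prop:competitor}
For every $R>0$ there is $\y\in\A$ with $|\II(\y)|^2\le26$ almost everywhere.
\end{prop}

\begin{proof}
Set $T:=6(R+1)$. We proceed in four steps.

\smallskip\noindent
{\em Step 1: Sectors.}
Let $f$ be a profile on $[0,b]$, $b\le T$, with values in $[a,3a]$. We fill the square $[0,b]^2$ as follows. Start with the block of $f$. On top of it, place side by side the blocks of the two profiles from Lemma~\ref{lem:block}. Repeat this on each new block, and truncate at height $b$. Every untruncated block has height at least $2a/T$, so finitely many blocks are used. For each split point $(u_0,v_0)$ with $v_0<b$, cut the square open along the \emph{slit} $\{u_0\}\times(v_0,b]$. We call the resulting closed topological disc the \emph{sector} of $f$.

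The right bank of a slit consists of left sides of blocks, so $\varphi=a$ there. The same holds on the left side of the sector. The left bank consists of right sides of blocks. Along it, $\varphi$ starts at $3a$, increases to $5a$, drops back to $3a$, and so on. Subtracting $2a$ from this trace gives a profile $f^*$ on $[0,b-v_0]$ with values in $[a,3a]$.

\smallskip\noindent
{\em Step 2: Gluing.}
Generation $0$ consists of sixteen sectors of the constant profile $a$ on $[0,T]$. We arrange them cyclically around their common lower left corner $O$, gluing alternately bottom to bottom and left side to left side.

Into each slit of a sector of generation $k$ we insert two sectors of generation $k+1$, namely those of $f^*$ and of the constant profile $a$ on $[0,b-v_0]$. Their lower left corners are placed at the split point, and their left sides are glued to each other. The bottom of the first is glued to the left bank, and the bottom of the second to the right bank.

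The side length decreases by at least $2a/T$ in each generation, so the process terminates. Each insertion attaches a disc along a boundary arc. The result is a closed disc $M$ made of finitely many cells, which we orient. Its boundary consists of the top and right sides of the sectors.

\smallskip\noindent
{\em Step 3: Compatibility.}
The matching rule applies between the cells of a block, between a block and the blocks on top of it, and along all the seams of Step 2. The only interior vertices it does not cover are $O$ and the split points. The total angle at $O$ is $16a=2\pi$. At a split point, the block below contributes $\pi$, the two blocks above contribute $\pi-3a$ and $a$, and the inserted sectors contribute $a$ each. The total is again $2\pi$. A curve in $\mathbb H^2$ is determined up to congruence by its geodesic curvature, so the cells around any interior point can be laid out together in $\mathbb H^2$. Thus the interior of $M$ is a smooth hyperbolic surface.

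On the cells of generation $k$, define ${\bf S}$ by \eqref{eq:shape} with $\epsilon=(-1)^k$ and with $J$ given by the orientation of $M$. Within a generation, $u$-lines are glued to $u$-lines and $v$-lines to $v$-lines. Between consecutive generations, $v$-lines are glued to $u$-lines. In both cases ${\bf S}{\bf t}$ has the same trace from the two sides of an edge with tangent ${\bf t}$. When the Codazzi equation $d^\nabla{\bf S}=0$ is integrated by parts cell by cell, the edge terms involve only ${\bf S}{\bf t}$ and therefore cancel. Hence ${\bf S}$ satisfies the Gauss and Codazzi equations in the sense of distributions.

\smallskip\noindent
{\em Step 4: The immersion.}
Define a continuous function $\eta$ on $M$ by $\eta=\eta_0+u+v$ on each sector. Here $\eta_0=0$ in generation $0$, and otherwise $\eta_0$ is the value of $\eta$ at the split point where the sector is attached. By induction, $\eta_0+b\ge T$ for a sector of side $b$, so $\eta\ge T$ on $\partial M$. On each cell, $|\nabla\eta|=1/\cos(\varphi/2)<6$. The distance from $O$ to $\partial M$ is thus at least $T/6=R+1$, and the exponential map at $O$ yields a local isometry from $B_{R+1}$ into the interior of $M$. We pull back ${\bf S}$ and apply Theorem~\ref{thm:Mardare}. The restriction to $B_R$ of the resulting immersion belongs to $\A$ and satisfies \eqref{eq:26}.
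\end{proof}

\section{Plates of Small Thickness}\label{sec:thickness}

We conclude by transferring Theorem~\ref{thm:main} to the energy $E=E^S+\theta^2E^B$ of \cite{BGM}.

\begin{cor}[Loss of regularity as $\theta\to0^+$]\label{cor:thickness}
Let $R\ge R_0$ and $\theta_n\to0^+$, and let $\y_n\in[H^2(B_R)]^3$ be a minimizer of $E$ for $\theta=\theta_n$ with mean value zero. Up to a subsequence, $\y_n$ converges strongly in $H^2$ to a minimizer $\y$ of \eqref{eq:problem}, and
\begin{equation}\label{eq:limit}
 \lim_{n\to\infty}\theta_n^{-2}E(\y_n)\le\inf_{\A\cap C^2}E^B-\kappa\,(c\log R-26)\,|B_R| .
\end{equation}
Moreover, let $\ell\ge2$ and $0<\alpha\le1$. For all $x\in B_R$ outside a set of area at most $C|B_R|/\log\ell$, we have along this subsequence
\[
 \|\y_n\|_{C^{2,\alpha}(B_\ell(x)\cap B_R)}\to\infty .
\]
\end{cor}

\begin{proof}
Since $E^S$ vanishes on $\A$, we have $E(\y_n)\le\theta_n^2\min_\A E^B$. Hence $\{\y_n\}$ is bounded in $H^2$ and $E^S(\y_n)\to0$. A subsequence converges weakly in $H^2$ and strongly in $W^{1,4}$ to some $\y\in\A$. By lower semicontinuity,
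\[
 E^B(\y)\le\liminf_{n\to\infty} E^B(\y_n)\le\limsup_{n\to\infty}\theta_n^{-2}E(\y_n)\le\min_\A E^B .
\]
So $\y$ is a minimizer, and both $E^B(\y_n)$ and $\theta_n^{-2}E(\y_n)$ tend to $E^B(\y)$. Because $E^B$ is a quadratic form equivalent to $\|D^2\cdot\|_{L^2}^2$, the convergence is strong. Estimate \eqref{eq:limit} now follows from \eqref{eq:EB} and Theorem~\ref{thm:main}(i).

If the $C^{2,\alpha}$ norms on $B_\ell(x)\cap B_R$ are bounded along a further subsequence, then $\y$ is $C^2$ on this set by the Arzel\`a--Ascoli theorem. Thus $x\in\Reg_\ell(\y)$, and Theorem~\ref{thm:main}(iii) completes the proof.
\end{proof}

For numerical methods, Theorem~\ref{thm:main} shows that a convergence analysis for \eqref{eq:problem} on large discs cannot assume a $C^2$ minimizer, and cannot build recovery sequences from smooth isometries. Working directly with $H^2$ deformations, as in \cite{BGM,BGNY}, is necessary.

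\end{document}
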